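\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Fano manifolds with half the maximal volume]{K\"ahler-Einstein Fano manifolds of Picard number one with at least half the maximal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
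\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a K\"ahler-Einstein Fano manifold of Picard number one and dimension $n\geq 1000$. We prove that its anti-canonical volume is at least $\frac12(n+1)^n$ exactly when $X$ is a projective space, a quadric, or an intersection of two quadrics. The same three families are the only ones that occur if the Einstein condition is replaced by a lower bound on the Ricci curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be an $n$-dimensional Fano manifold with a K\"ahler-Einstein metric. Fujita \cite{F} proved that $(-K_X)^n\geq (n+1)^n$ forces $X\simeq\pr^n$. Liu \cite{Liu} extended this to singular varieties, and Zhang \cite{Z} to K\"ahler metrics with a lower Ricci bound. Li and Miao \cite{LM} found the next value: if $X\not\simeq\pr^n$, then $(-K_X)^n\leq 2n^n$, with equality only for the quadric $Q^n$ and for $\pr^1\times\pr^{n-1}$. Li, Miao and Zhang \cite{LMZ} obtained that gap under a lower Ricci bound, and its local counterpart is the subject of the preprint \cite{OAI}.

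These results describe the manifolds whose volume is at least about $2/e=0.73\ldots$ times that of $\pr^n$. For Picard number one and large $n$, we carry the classification down to one half. This range contains manifolds with moduli and with finite automorphism groups.

\begin{thm}[Main Theorem]\label{mainthm}
Let $X$ be a Fano manifold of Picard number one and dimension $n\geq 1000$ which admits a K\"ahler-Einstein metric, or is merely K-semistable. Then
\[
(-K_X)^n\geq\tfrac12(n+1)^n
\]
if and only if $X$ is $\pr^n$, $Q^n$, or a smooth complete intersection of two quadrics in $\pr^{n+2}$.

In particular, if $X\not\simeq\pr^n, Q^n$, then $(-K_X)^n\leq 4(n-1)^n$, with equality exactly for the intersections of two quadrics.
\end{thm}

Every smooth intersection of two quadrics is K\"ahler-Einstein \cite{AGP}, so the last bound is optimal. Theorem \ref{mainthm} follows from a statement with no stability hypothesis. Let $\delta(X)$ be the stability threshold of \cite{FO, BJ}, and put
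\[
\beta(X):=\min\{1,\delta(X)\},\qquad
\Theta(X):=\frac{\beta(X)^n(-K_X)^n}{(n+1)^n}.
\]

\begin{thm}\label{theta_thm}
Let $X$ be a Fano manifold of Picard number one and dimension $n\geq 1000$. If $\Theta(X)\geq 1/2$, then $X$ is $\pr^n$, $Q^n$, or a smooth complete intersection of two quadrics.
\end{thm}

\begin{corollary}\label{ricci_cor}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq 1000$ with $b_2(X)=1$ and $\Ric\omega\geq(n+1)\omega$. Normalize the Fubini-Study metric by $\Ric\omega_{FS}=(n+1)\omega_{FS}$. If $\vol(X,\omega)\geq\frac12\vol(\pr^n,\omega_{FS})$, then $X$ is biholomorphic to one of the manifolds in Theorem \ref{theta_thm}.
\end{corollary}

\begin{remark}
Some restriction on $n$ is necessary, since the $8$-dimensional Grassmannian $G(2,6)$ has $\Theta=14(2/3)^8>1/2$. The number $1000$ has not been optimized. Without the hypothesis on the Picard number the list is longer: it contains $\pr^k\times\pr^{n-k}$ for $k\leq 3$, $\pr^1\times Q^{n-1}$ and $(\pr^1)^2\times\pr^{n-2}$. We do not obtain a classification in that case.
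\end{remark}

As in \cite{F}, we bound the volume by counting initial forms of pluri-anticanonical sections with respect to a valuation. The idea of adapting the valuation to a minimal rational curve is due to Li and Miao \cite{LM}, whose count depends only on the normal bundle of the curve. We sharpen the count using the geometry of the variety of minimal rational tangents $\sC_x$ of Hwang and Mok. Its second fundamental form shows that a nonlinear $\sC_x$ has codimension at most three. A second count, which reduces to at most six points in $\pr^1$, $\pr^2$ or $\pr^3$, leaves only smooth hypersurfaces and intersections of two quadrics. A theorem of Hwang \cite{H3} settles the first case. In the second we construct a flat bundle from jets and deduce that $X$ has index $n-1$.

Section \ref{prelim_section} contains the counting inequality and the facts on rational curves that we use. Valuations along a curve are treated in Section \ref{curve_section}, and valuations at a general point in Section \ref{point_section}. Section \ref{index_section} computes the index. The results above are proved in Section \ref{proof_section}.

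We work over $\C$ and write $a_+:=\max\{a,0\}$. We set
\[
c_k:=\frac{(k+1)^k}{k!},\qquad \gamma_k:=e^{-k}c_k,\qquad g(\lambda):=\frac{e^{\lambda-1}}{\lambda}.
\]
Since $c_k/c_{k-1}=(1+1/k)^k$, the sequence $\gamma_k$ decreases, while $\gamma_k\sqrt{k+1}$ increases to $e/\sqrt{2\pi}$. In particular,
\begin{equation}\label{error_eq}
\gamma_k<1.01\,\gamma_n\qquad\text{if } n\geq 1000 \text{ and } k\geq n-18.
\end{equation}

\section{Preliminaries}\label{prelim_section}

From now on $X$ is an $n$-dimensional Fano manifold, $\Theta:=\Theta(X)$ and $R_k:=H^0(X,-kK_X)$.

\subsection{Initial forms}

Fix analytic coordinates $x_1,\dots,x_n$ centered at a point of $X$, weights $w_1,\dots,w_n\geq 0$, and a local frame of $-K_X$. The \emph{initial form} of a section is the part of lowest weight of its Taylor series. The initial forms of the elements of $R_k$ span a graded space $\ini(R_k)$ of dimension $\dim R_k$. Let $kS_k$ be the average weight of a homogeneous basis of it. Then
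\begin{equation}\label{delta_eq}
\delta(X)\cdot\limsup_{k\to\infty}S_k\leq w_1+\dots+w_n.
\end{equation}
Indeed, positive weights define a quasi-monomial valuation of log discrepancy $\sum w_i$, and \eqref{delta_eq} is the valuative description of $\delta(X)$ in \cite{BJ}. The general case follows because $S_k$ is nondecreasing in the weights. We also recall that $\delta(X)\geq 1$ if $X$ is K-semistable \cite{FO, BJ}, and hence if $X$ is K\"ahler-Einstein.

The next lemma is a form of the counting argument of \cite{F, LM}.

\begin{lemma}\label{count_lem}
Write $n=N+s$. Assume that the last $s$ weights equal $1$, and put $A:=w_1+\dots+w_N$. Let $W_1\subset W_2\subset\cdots$ be graded subspaces of $\C[x_1,\dots,x_N]$, and let $\mu$ be a finite measure on $\R_{\geq 0}$, such that:
\begin{itemize}
\item in each weight, the dimension of $\ini(R_k)$ is at most that of $W_k[x_{N+1},\dots,x_n]$;
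\item $\limsup_k k^{-N}\sum_j\varphi(j/k)\dim(W_k)_j\leq\int\varphi\,d\mu$ for every continuous function $\varphi\geq 0$ with compact support.
\end{itemize}
Then, for all $\theta,\lambda>0$,
\begin{align}
c_n\Theta&\leq\frac{1}{\theta\,(s+1)!}\int(s+\theta+A-t)_+^{s+1}\,d\mu(t),\label{power_eq}\\
c_n\Theta&\leq c_s\,g(\lambda)^s\int e^{\lambda(A-t)}\,d\mu(t).\label{exp_eq}
\end{align}
\end{lemma}

\begin{proof}
Put $T:=A+s+\theta$ and $l:=\lceil k/\beta(X)\rceil\geq k$. Then
\[
\sum_j\Bigl(T-\frac jl\Bigr)\dim\ini(R_k)_j\leq
\sum_j\Bigl(T-\frac jl\Bigr)_+\dim W_l[x_{N+1},\dots,x_n]_j.
\]
Divide by $l^n$ and let $k\to\infty$. Since $l^{-n}\dim R_k\to c_n\Theta$, the lower limit of the left side is at least $\theta c_n\Theta$ by \eqref{delta_eq}. The upper limit of the right side is at most $\int(T-t)_+^{s+1}d\mu/(s+1)!$. This proves \eqref{power_eq}. For \eqref{exp_eq}, take $\theta=1/\lambda$ and use $y_+^{s+1}\leq((s+1)/(e\lambda))^{s+1}e^{\lambda y}$.
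\end{proof}

\subsection{Minimal rational curves}

Fix a dominating irreducible component $\sK$ of the normalized space of rational curves on $X$, of the smallest possible anti-canonical degree $d$. We put
\[
p:=d-2,\qquad m:=d-1,\qquad q:=n-m.
\]
A curve $f\colon\pr^1\to X$ in $\sK$ is \emph{standard} if $f^*T_X\simeq\sO(2)\oplus\sO(1)^p\oplus\sO^q$. Let $\ev\colon\sU\to X$ be the evaluation map of the universal family. It is smooth along free curves. For general $x\in X$, the tangent directions of the curves through $x$ form the \emph{variety of minimal rational tangents} $\sC_x\subset\pr(T_xX)$. Its components are permuted transitively by monodromy.

\begin{thm}\label{known_thm}
For a general point $x\in X$, the following hold.
\begin{enumerate}
\item\label{known1} \textup{(\cite{Ke, HM2, H1})} The fiber $\sU_x$ is smooth and projective of pure dimension $p$, and the tangent map $\sU_x\to\sC_x$ is the normalization. It is an immersion exactly at the standard curves.
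\item\label{known2} \textup{(\cite{HM1}, \cite[\S 2]{H1})} Let $\sD$ be the distribution near $x$ spanned by one component of the varieties of minimal rational tangents, and let $\Sigma\subset\sD_x$ be the cone over that component. The Frobenius bracket $\bigwedge^2\sD_x\to T_xX/\sD_x$ vanishes on $v\wedge T_v\Sigma$ for general $v\in\Sigma$.
\item\label{known3} \textup{(\cite{CMSB})} If $q=0$, then $X\simeq\pr^n$.
\end{enumerate}
If $X$ has Picard number one, then moreover:
\begin{enumerate}
\setcounter{enumi}{3}
\item\label{known4} \textup{(\cite{HM1}, \cite[\S 2]{H1})} If $\sC_x$ does not span $T_xX$, then the distribution that it spans is not integrable.
\item\label{known5} \textup{(\cite[Proposition 2.2]{H2})} If the components of $\sC_x$ are linear, then they are pairwise disjoint.
\item\label{known6} \textup{(\cite{H3})} If $n\geq 4$ and $\sC_x$ is a smooth hypersurface, then $X\simeq Q^n$.
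\end{enumerate}
\end{thm}

Note that $q$ is the codimension of $\sC_x$. For a subset $\Sigma\subset\C^N$ we set
\[
W_k(\Sigma):=\{F\in\C[x_1,\dots,x_N]\mid\partial_v^{\,kd+1}F=0\text{ for all }v\in\Sigma\}.
\]
This space depends only on the closed cone generated by $\Sigma$. If $\Sigma$ is a coordinate subspace, it consists of the polynomials of degree at most $kd$ in the corresponding variables.

\section{Valuations along a standard curve}\label{curve_section}

The Picard number is arbitrary in this section.

\subsection{The second fundamental form}\label{second_section}

Let $f$ be a standard curve. Since $f$ is an immersion, it extends to a local biholomorphism from a manifold containing $C=\pr^1$, and we work on that manifold. Cover $C$ by two discs, and choose coordinates $(t,y,z)$ and $(t',y',z')$ in $\C\times\C^p\times\C^q$ around them, adapted to the splitting of the normal bundle. Let $I=(y,z)$ be the ideal of $C$. We may arrange that
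\begin{equation}\label{glue_eq}
\begin{gathered}
t'\equiv 1/t \pmod I,\qquad y'\equiv y/t \pmod{I^2},\\
z'\equiv z-Q(y)/t \pmod{(z)I+I^3},
\end{gathered}
\end{equation}
where $Q=(Q_1,\dots,Q_q)$ is a tuple of quadratic forms. Indeed, a term $t^iy^\alpha$ of $z'-z$ with $|\alpha|=2$ can be absorbed in $z$ if $i\geq 0$, and in $z'$ if $i\leq -2$. We choose frames of $-K_X$ whose transition function is $t^d$ modulo $I$.

The deformations of $C$ through $(t_0,0,0)$ are parametrized by $\eta\in\C^p$, with $y=\eta(t-t_0)+O(|\eta|^2)$ and $z=O(|\eta|^2)$. By \eqref{glue_eq}, regularity of $z'$ at $t'=0$ forces $z=Q(\eta)(t-t_0)+O(|\eta|^3)$. Their tangent directions are therefore
\begin{equation}\label{germ_eq}
\bigl(1,\ \eta+O(|\eta|^2),\ Q(\eta)+O(|\eta|^3)\bigr).
\end{equation}
The same holds in the other chart with $-Q$ in place of $Q$. Thus, at \emph{every} point of $C$, the tuple $Q$ is the second fundamental form of the germ of tangent directions. In particular, $Q=0$ for a general curve if and only if the components of $\sC_x$ are linear.

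For $h=0,1,2$, take coordinates $(u_0,\dots,u_p,v_1,\dots,v_h)$ on $\R^{m+h}$ and put
\[
\sigma:=d-u_1-\dots-u_p,\qquad U:=2(v_1+\dots+v_h)-\sigma.
\]
Let $P_h\subset\R_{\geq 0}^{m+h}$ be the polytope defined by the first $h+1$ of the inequalities
\[
u_0\leq\sigma,\qquad v_1\leq\sigma,\qquad v_1+v_2\leq\sigma+u_1.
\]

\begin{lemma}\label{polytope_lem}
Let $a:=\dim\langle Q_1,\dots,Q_q\rangle$. Assume that $(h,b)=(0,2)$, or that $a=1$ and $(h,b)=(1,3)$, or that $a\geq 2$ and $(h,b)=(2,2)$. Put $s:=q-h$ and $Y:=(2h-2-U)/b$. Then, for all $\theta,\lambda>0$,
\[
c_n\Theta\leq\frac{1}{\theta\,(s+1)!}\int_{P_h}(s+\theta+Y)_+^{s+1},\qquad
c_n\Theta\leq c_s\,g(\lambda)^s\int_{P_h}e^{\lambda Y}.
\]
\end{lemma}

The case $h=0$ is the count made in \cite{LM}.

\begin{proof}
If $h=1$, we arrange that $Q_i=0$ for $i\geq 2$. We then argue with $b\in(2,3)$ and let $b\to 3$ at the end. Give $t$ weight $0$, each $y_i$ weight $1$, each of $z_1,\dots,z_h$ weight $2$, and the other $z_i$ weight $b$. The error terms in \eqref{glue_eq} have higher weight than the displayed terms. Hence the initial forms $F$ and $F'$ of an element of $R_k$ in the two charts satisfy
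\[
F(t,y,z)=t^{kd}F'\bigl(1/t,\ y/t,\ z-Q(y)/t\bigr).
\]
So $F$ is a polynomial. On any line with direction $(1,\eta,Q(\eta))$, the arguments of $F'$ stay bounded as $t\to\infty$. Therefore $F\in W_k(\Sigma)$, where $\Sigma$ is the closed cone generated by these directions.

The graded pieces of $W_k(\Sigma)$ are finite dimensional. Suppose that a diagonal one-parameter group degenerates $\Sigma$ to a cone containing $\Sigma'$. Then the limit of each piece lies in $W_k(\Sigma')$, so we may replace $\Sigma$ by $\Sigma'$ when bounding dimensions.

First, rescaling $z_i$ lets us replace $Q_i$ by $0$ for $i>h$. If $h\geq 1$, choose the first basis vector $e_1\in\C^p$ general, with $Q_1(e_1)=1$. If $h=2$, subtract a multiple of $Q_1$ from $Q_2$ so that $Q_2(e_1)=0$. Since $Q_2/Q_1$ is not constant, we may take $y_2$ to be the differential of $Q_2$ at $e_1$. Rescaling $y_2,\dots,y_p$ and $z_2$ now replaces $Q_1$ by $y_1^2$ and, if $h=2$, replaces $Q_2$ by $y_1y_2$.

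For $h=2$, the resulting cone in $\C^{m+2}$ is the cubic scroll
\[
tz_1-y_1^2=tz_2-y_1y_2=y_1z_2-y_2z_1=0.
\]
It has the initial ideal $(tz_1,tz_2,y_1z_2)$, so it degenerates to
\[
\{z_1=z_2=0\}\cup\{t=z_2=0\}\cup\{t=y_1=0\}.
\]
For $h=1$, the cone $tz_1=y_1^2$ degenerates to $tz_1=0$. For $h=0$, the cone is $\C^m$. In each case the space $W_k$ of the final union of coordinate subspaces is spanned by the monomials with exponent in $kP_h$.

On $P_h$ the weight function is $d+U$, and the weights of $t,y,z_1,\dots,z_h$ add up to $d-2+2h$. Divide all weights by $b$ and apply Lemma \ref{count_lem}.
\end{proof}

\subsection{Integrals over the polytopes}

Replace $d$ by a variable $D\geq 0$ in the definition of $\sigma$, keeping $p$ fixed. Then $P_h$ becomes the slice $D=d$ of a cone. Let $\mu_h$ be the image under $U$ of the measure $e^{-D}dD\,du\,dv$ on this cone, and set $Z_h(\xi):=\int e^{-\xi U}d\mu_h$.

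\begin{lemma}\label{integral_lem}
Let $0\leq \xi<1$.
\begin{enumerate}
\item\label{int1} We have
\[
Z_0=\frac1{(1-\xi)^2},\quad Z_1=\frac2{(1-\xi^2)^2},\quad
Z_2=\frac{5+\xi}{(1-\xi)^2(1+\xi)^3(1+2\xi)}.
\]
The moments of $\mu_2$ of orders $0,\dots,4$ are $5,\,14,\,84,\,576,\,5256$.
\item\label{int2} We have $\int_{P_h}U^i=\frac{d^{m+h+i}}{(m+h+i)!}\int U^id\mu_h$ for $i\geq 0$.
\item\label{int3} We have $\int_{P_h}e^{-\xi U}\leq c_mZ_h(\xi)$ for $h=0,1$, and
\[
\int_{P_2}e^{-\xi U}\leq c_m\,\frac d{d+1}\,Z_2\Bigl(\frac{d\,\xi}{d+2}\Bigr).
\]
\item\label{int4} If $p\geq 3$, the image under $U$ of Lebesgue measure on $P_2$ is at most $\gamma_{p-3}e^m\mu_2$. Moreover, $d\mu_2\leq 8e^{-U/2}dU$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{int1} Use $\sigma$ as a coordinate in place of $D$. Integrating out $u_0$ and the unconstrained $u_i$ leaves the density $\sigma e^{-\sigma}$ for $h\leq 1$, and $\sigma e^{-\sigma-u_1}$ for $h=2$. This gives $Z_0$. Integration over $v$ gives
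\[
2\xi Z_1=Z_0-\frac1{(1+\xi)^2},\qquad 2\xi Z_2=Z_1-\frac2{(1+\xi)^3(1+2\xi)}.
\]
The moments are read from $Z_2(-\xi)=5+14\xi+42\xi^2+96\xi^3+219\xi^4+\cdots$.

\eqref{int2} This follows from homogeneity in $D$.

\eqref{int3} The Taylor coefficients of $Z_0$ and $Z_1$ are nonnegative, and $d^{m+j}/(m+j)!\leq c_m$ for $j\geq 0$. So the first assertion follows from \eqref{int2}. For $h=2$, the volume of $P_2$ is $5c_md/(d+1)$. Moreover, $\mu_2/5$ is the law of $DU/d$, where $U$ is evaluated at a uniform point of $P_2$, and $D$ is an independent Gamma variable of mean $d+2$. Apply Jensen's inequality in $D$.

\eqref{int4} For $j\geq 1$ and $y\in\R$ we have
\begin{equation}\label{pointwise_eq}
\frac{(d-y)_+^j}{j!}\leq\frac{j^je^{-j}}{j!}\,e^{d-y}=\gamma_{j-1}\,e^{m-y}.
\end{equation}
On $P_2$, integrating out $u_0,u_2,\dots,u_p$ leaves the density $\sigma(d-\sigma-u_1)_+^{p-2}/(p-2)!$. This proves the first assertion. For the second, the constraints read $v_1\leq\sigma$ and $u_1\geq(U-\sigma)/2$, and $dv_2=dU/2$. So the density of $\mu_2$ is at most $\frac12\int_0^\infty\sigma^2e^{-\sigma}e^{(\sigma-U)/2}d\sigma=8e^{-U/2}$.
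\end{proof}

\subsection{Consequences for the degree of the curves}

\begin{proposition}\label{curve_prop}
Assume that $n\geq 1000$ and $\Theta\geq 1/2$. Then $\min\{m,q\}\leq 9$. If the components of $\sC_x$ are not linear, then $q\leq 3$.
\end{proposition}

\begin{proof}
We apply Lemmas \ref{polytope_lem} and \ref{integral_lem} to a general curve. Taking $h=0$ and $\lambda=1$ gives
\[
\Theta\leq\frac4e\cdot\frac{\gamma_m\gamma_q}{\gamma_n}\leq\frac4{\sqrt{2\pi}}\sqrt{\frac{n+1}{(m+1)(q+1)}}.
\]
If $m,q\geq 10$, then $(m+1)(q+1)\geq 11(n-9)$ and the right side is less than $0.49$. This proves the first assertion.

Now suppose that $a\geq 1$ and $q\geq 4$. Using \eqref{error_eq}, we show in each case that $\Theta<1.01\cdot 0.495<1/2$. Note that $27e^{-4}<0.4946$.

\emph{Case 1: $a=1$.} Take $h=1$ and $\lambda=1$. If $m\geq 3$, then
\[
\Theta\leq\frac{81}{32e}\cdot\frac{\gamma_m\gamma_{q-1}}{\gamma_n}\leq 1.01\cdot\frac{81}{32e}\gamma_3=1.01\cdot 27e^{-4}.
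\]
Otherwise $m=2$, and Lemma \ref{integral_lem} \eqref{int2} gives
\[
\int_{P_1}e^{-U/3}=27\sum_{i\geq 0}\frac{2i+2}{(2i+3)!}=\frac{27}e.
\]
This yields the same bound.

\emph{Case 2: $a\geq 2$ and $m\leq 9$.} Here $m\geq 3$. Taking $h=2$ and $\lambda=1$ gives
\[
\frac{\Theta}{1.01}\leq\frac{\gamma_m}e\cdot\frac d{d+1}\,Z_2\Bigl(\frac d{2d+4}\Bigr).
\]
The function $Z_2$ is convex, and $Z_2(1/3)=243/80<88/27=Z_2(1/2)$. Hence the right side is less than $0.475$, $0.477$, $0.449$ for $m=3,4,5$ respectively. For $m\geq 6$ it is at most $88\gamma_6/(27e)<0.486$.

\emph{Case 3: $a\geq 2$ and $4\leq q\leq 9$.} Take $h=2$ and use Lemma \ref{integral_lem} \eqref{int4}. For $q=4$, the choice $\theta=3/2$ gives
\begin{align*}
\frac{e^4\Theta}{1.01}&\leq\frac1{72}\Bigl(\int(9-U)^3d\mu_2+\int(U-9)_+^3d\mu_2\Bigr)\\
&\leq\frac{1935+768e^{-9/2}}{72}<27.
\end{align*}
For $q=5$, the same choice gives
\[
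\frac{\Theta}{1.01}\leq\frac{e^{-5}}{576}\int(11-U)^4d\mu_2=\frac{39565}{576}e^{-5}<0.463.
\]
For $q=6,7,8,9$, the choice $\lambda=0.7$ gives
\[
\frac{\Theta}{1.01}\leq\gamma_{q-2}\,g(0.7)^{q-2}e^{-1.3}Z_2(0.35),
\]
which is less than $0.494$, $0.479$, $0.470$, $0.466$ respectively.
\end{proof}

\section{Valuations at a general point}\label{point_section}

\subsection{Vector fields}

Let $x\in X$ be general, and let $v\in T_xX$ be tangent to a standard curve of $\sK$. Since the curve is free, it lies in an $(n-1)$-dimensional family $f_\alpha$ such that $(t,\alpha)\mapsto f_\alpha(t)$ is a local biholomorphism onto a neighborhood of $x$. Put $\zeta:=\partial/\partial t$, scaled so that $\zeta(x)=v$. As $f_\alpha^*(-K_X)\simeq\sO(d)$, there is a local frame of $-K_X$ in which $\zeta^{kd+1}\phi=0$ for all $\phi\in R_k$.

Now choose coordinates at $x$ with positive weights, and let $\bar\zeta$ be the part of $\zeta$ of lowest weight. A change of frame multiplies initial forms by a constant. Therefore
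\begin{equation}\label{field_eq}
\bar\zeta^{\,kd+1}\ini(R_k)=0.
\end{equation}
This is a variant of differentiation at a general point, as in \cite{EKL}.

\subsection{Linear varieties of minimal rational tangents}

\begin{proposition}\label{linear_prop}
Assume that $X$ has Picard number one, $n\geq 1000$, $q\geq 1$, and the components of $\sC_x$ are linear. Then $\Theta<1/2$.
\end{proposition}

\begin{proof}
Suppose that $\Theta\geq 1/2$. By Theorem \ref{known_thm} \eqref{known2}, \eqref{known4} and \eqref{known5}, the variety $\sC_x$ has at least two components, and they are disjoint. Thus $m\leq q$, and $m\leq 9$ by Proposition \ref{curve_prop}.

Suppose that the cones over $j$ of the components form a direct sum, where $jm\leq 18$. Take coordinates in which they are coordinate subspaces. Give the corresponding $jm$ coordinates a weight $w\in(1/2,1)$, and the others weight $1$. Since $w-1>-w$, we have $\bar\zeta=\partial_v$ for $v$ in any of these cones. So \eqref{field_eq} bounds the degree in each of the $j$ groups of variables by $kd$. Applying \eqref{exp_eq} with $\lambda=1$ and letting $w\to 1/2$, we obtain
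\[
\Theta\leq 1.01\,a_m^j,\qquad a_m:=e^{-m}\int_{u\in\R^m_{\geq 0},\ |u|\leq d}e^{(m-|u|)/2}\,du,
\]
where $|u|:=\sum u_i$. We have $a_1=4e^{-1}\sinh\frac12<0.77$ and $a_2=4e^{-1}(1-\frac52e^{-3/2})<0.66$. For $m\geq 3$,
\[
a_m=e^{-m-1/2}\sum_{i\geq 0}\frac{2^{-i}d^{m+i}}{(m+i)!}\leq 2e^{-1/2}\gamma_3<0.66.
\]
This is a contradiction if $m\geq 2$ (take $j=2$), or if $m=1$ and $\sC_x$ spans at least three dimensions (take $j=3$).

In the remaining case $d=2$, and two fields $\zeta_1,\zeta_2$ as above span a distribution which is not integrable, by Theorem \ref{known_thm} \eqref{known4}. Put $\zeta_3:=[\zeta_1,\zeta_2]$. Define coordinates by applying $\exp(x_1\zeta_1)\exp(x_2\zeta_2)\exp(x_3\zeta_3)$ to a transversal of codimension three. Then
\[
\zeta_1=\partial_1,\qquad \zeta_2\equiv\partial_2+x_1\partial_3\pmod{(x_1^2,\,x_1x_2)}.
\]
Use the weights $(w,w,2w,1,\dots,1)$ with $1/3<w<1/2$. Then $\bar\zeta_1=\partial_1$ and $\bar\zeta_2=\partial_2+x_1\partial_3$. These generate the nilpotent radical $\mathfrak n$ of a Borel subalgebra of $\mathfrak{sl}_3$. The space $W_k\subset\C[x_1,x_2,x_3]$ killed by their $(2k+1)$-st powers is dual to
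\[
U(\mathfrak n)\big/\bigl(U(\mathfrak n)\bar\zeta_1^{\,2k+1}+U(\mathfrak n)\bar\zeta_2^{\,2k+1}\bigr),
\]
which is the irreducible $\mathfrak{sl}_3$-module of highest weight $(2k,2k)$. By Weyl's character formula, its Hilbert series for the weights $(1,1,2)$ is
\[
\frac{(1-T^{2k+1})^2(1-T^{4k+2})}{(1-T)^2(1-T^2)}.
\]
This is also the series of the monomials with exponent in $[0,2k]^3$. Applying \eqref{exp_eq} with $\lambda=1$ and letting $w\to 1/3$, we reach the contradiction
\[
\Theta\leq 1.01\,e^{-3}\bigl(6\sinh\tfrac13\bigr)^2\bigl(3\sinh\tfrac23\bigr)<0.45.\qedhere
\]
\end{proof}

\subsection{Reduction to finite sets}

Let $Z\subset\pr^r$ be a nonempty finite set. Let $H$ and $E$ be the hyperplane class and the exceptional divisor on the blowup of $Z$. We put
\[
\vol_Z(D,t):=\vol(DH-t_+E),\qquad f_Z(t):=\frac1{r!}\int_0^\infty e^{t-D}\vol_Z(D,t)\,dD.
\]
Both functions decrease when $Z$ grows, and $f_Z(t)=e^t$ for $t\leq 0$. By homogeneity,
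\begin{equation}\label{I_eq}
I(Z):=\int_\R f_Z(t)\,dt=1+(r+1)\int_0^\infty\vol_Z(1+y,y)\,dy.
\end{equation}

\begin{lemma}\label{points_lem}
\begin{enumerate}
\item\label{points1} If $r=1$ and $\#Z=\ell\geq 2$, then $I(Z)=\ell/(\ell-1)$.
\item\label{points2} If $r=2$ and $Z$ contains four points in linearly general position, then $I(Z)\leq 4$. If moreover $\#Z\geq 5$, then $I(Z)\leq 29/8$.
\item\label{points3} If $r=3$ and $Z$ contains six points in linearly general position, then $I(Z)<\infty$ and $\int(6-t)_+f_Z(t)\,dt<39.2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion \eqref{points1} follows from \eqref{I_eq}. For the others we use the Hodge inequality $\vol(M)(N^r)^{r-1}\leq(M\cdot N^{r-1})_+^r$, valid when $N$ is nef and big.

\eqref{points2} For the four points, $2H-E$ is nef of square zero. Hence $\vol_Z(1+y,y)$ is at most $(1+y)^2-4y^2$ for $y\leq 1$, and vanishes for $y\geq 1$. This gives $I(Z)\leq 4$. After adding any fifth point, $N:=3H-E$ is a sum of two nef classes, and $N^2=4$. Therefore
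\[
I(Z)\leq 1+3\int_0^{1/2}\bigl((1+y)^2-5y^2\bigr)dy+\frac34\int_{1/2}^1(3-2y)^2dy=\frac{29}8.
\]

\eqref{points3} We may assume that $\#Z=6$. The ideal of $Z$ is generated by quadrics \cite[Theorem 1]{GL}, so $N:=2H-E$ is nef, and $N^3=2$. For $t\geq 0$ we get $\vol_Z(D,t)\leq 2(2D-3t)_+^3$. For $D=2t+w$ with $w\geq 0$ we have, more precisely,
\[
\vol_Z(D,t)=D^3-6t^3=2(2D-3t)^3-18tw^2-15w^3.
\]
Thus $f_Z(t)\leq 16e^{-t/2}-(15+6t)e^{-t}$ for $t\geq 0$. Since $\int_0^6(6-t)(15+6t)e^{-t}dt\geq 99$, the integral in question is at most $7+(128+64e^{-3})-99<39.2$.
\end{proof}

\begin{lemma}\label{section_lem}
Assume that $n\geq 1000$ and $q\leq 3$. Let $\sC'$ be a union of components of $\sC_x$ which has codimension $r\geq 1$ in its linear span. Assume that these spans form an integrable distribution near $x$, possibly equal to $T_X$. Let $Z$ be the intersection of $\sC'$ with a general $\pr^r$ in the span, and assume that $I(Z)<\infty$. Then
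\[
\Theta\leq 1.01\,e^{-q}c_{q-r}I(Z).
\]
If $r=q=3$, then also $\Theta\leq 1.01\,e^{-3}\cdot\frac14\int(6-t)_+f_Z(t)\,dt$.
\end{lemma}

\begin{proof}
Take coordinates of which the last $s:=q-r$ are constant on the leaves. Give these weight $1$, and give the other $m+r$ coordinates weight $\varepsilon>0$. Let $\Sigma\subset\C^{m+r}$ be the cone over $\sC'$. For general $v\in\Sigma$ the field $\zeta$ is tangent to the leaves, so $\bar\zeta=\partial_v$. By \eqref{field_eq}, Lemma \ref{count_lem} applies with $W_k=W_k(\Sigma)$.

A form $F\in W_k(\Sigma)$ of degree $l$ has multiplicity at least $l-kd$ at every point of $\sC'$. Fix $p$ general hyperplanes. Divide $F$ by the highest possible power of the equation of the first hyperplane, restrict to that hyperplane, and continue with the next one. No hyperplane contains a component of the preceding linear section of $\sC'$, so the bound on the multiplicities is preserved. Filtering by the exponents $\alpha$ of these powers, in lexicographic order, gives
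\[
\dim W_k(\Sigma)_l\leq\sum_{\alpha\in\Z_{\geq 0}^p}h^0\bigl((l-|\alpha|)H-(l-kd)_+E\bigr).
\]
Put $l=k(d+t)$ and let $k\to\infty$. The limiting density in the variable $t\geq -d$ is at most
\[
\int_0^\infty\frac{(d+t-D)_+^{p-1}}{(p-1)!}\cdot\frac{\vol_Z(D,t)}{r!}\,dD\leq\gamma_{p-2}\,e^mf_Z(t),
\]
by \eqref{pointwise_eq}. For the first assertion, use \eqref{exp_eq} with $\lambda=1$, let $\varepsilon\to 0$, and apply \eqref{error_eq}. For the second, use \eqref{power_eq} with $\varepsilon=1$, $s=0$, $A=n=d+2$ and $\theta=4$.
\end{proof}

\subsection{Nonlinear varieties of minimal rational tangents}

\begin{lemma}\label{degree_lem}
Assume that $n\geq 1000$ and $q\leq 3$. Let $\sC'$ be a nonlinear component of $\sC_x$, of degree $\ell$ and of codimension $r$ in its span.
\begin{enumerate}
\item\label{degree1} If $\ell\leq 2r+1$, then $\sC'$ is, in its span, a smooth quadric hypersurface, a smooth cubic hypersurface, or a smooth complete intersection of two quadrics.
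\item\label{degree2} The distribution $\sD$ spanned by $\sC'$ near $x$ is integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{degree1} Let $M$ be the normalization of $\sC'$, which is smooth, and let $\psi$ be the pullback of $\sO(1)$. A general projection makes $M$ a finite cover of $\pr^p$ of degree $\ell\leq 7$. By \cite{Laz}, such a cover has the Betti numbers of $\pr^p$ up to degree $p+1-\ell$. So $M$ has Picard number one. Since $\psi^p=\ell<2^p$, the class $\psi$ is numerically primitive, and $K_M\equiv(\kappa-p+1)\psi$ for an integer $\kappa$.

A general curve section $B\subset M$ satisfies $\deg K_B=\kappa\ell$ and $h^0(B,\psi)\geq r+2>\ell/2+1$. By Clifford's theorem $\psi|_B$ is nonspecial. So the genus of $B$ is at most $\ell-r-1<\ell/2$, and $\kappa\leq 0$. By \cite{KO, TF}, the pair $(M,\psi)$ is a projective space, a quadric, or a del Pezzo manifold. In the last case $\ell\leq 4$, because $p\geq 7$, and $h^0(\psi)=p+\ell-1$. The del Pezzo manifolds of degrees $3$ and $4$ are the cubics and the intersections of two quadrics.

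The conditions $h^0(\psi)\geq p+r+1$, $r\geq 1$ and $\ell\leq 2r+1$ leave $(r,\ell)=(1,2),(1,3),(2,4)$. In each case the normalization map is given by the complete very ample system $|\psi|$.

\eqref{degree2} We may assume that $r<q$, so that $r\leq 2$. Suppose that some scalar component $\omega$ of the Frobenius bracket has rank $2j>0$. Let $B\subset\sD_x/\ker\omega\simeq\C^{2j}$ be the closure of the image of the cone over $\sC'$. By Theorem \ref{known_thm} \eqref{known2}, the one-form $\omega(v,dv)$ vanishes on $B$. So $B$ is isotropic and $\dim B\leq j$. As $B$ is an irreducible cone which spans $\C^{2j}$, we have $\dim B\geq 2$. Also $r\geq 2j-\dim B$. Hence $r=j=\dim B=2$.

Thus $\sC'$ is a cone, with nonempty vertex, over a nondegenerate curve in $\pr^3$. The normalization of such a cone is singular along the vertex, contrary to Theorem \ref{known_thm} \eqref{known1}.
\end{proof}

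\begin{proposition}\label{nonlinear_prop}
Assume that $X$ has Picard number one, $n\geq 1000$, $\Theta\geq 1/2$, and the components of $\sC_x$ are not linear. Then $\sC_x\subset\pr(T_xX)$ is a smooth hypersurface or a smooth complete intersection of two quadrics.
\end{proposition}

\begin{proof}
By Proposition \ref{curve_prop} we have $1\leq q\leq 3$. Let $\sC'$, $r$, $\ell$ be as in Lemma \ref{degree_lem}. That lemma gives $\ell\geq 4$ if $r=2$, and $\ell\geq 8$ if $r=3$. By the general position theorem, a general zero-dimensional linear section of $\sC'$ is in linearly general position. We now apply Lemmas \ref{points_lem} and \ref{section_lem}.

\emph{The case $q=3$.} Apply the lemmas to $\sC'$. For $r=1,2,3$ they bound $e^3\Theta/1.01$ by $2c_2=9$, by $4c_1=8$ and by $9.8$ respectively. So $\Theta<0.493$, a contradiction.

\emph{The case $q=2$.} If $\sC_x$ lay in a hyperplane, each component would span that hyperplane. This is impossible by Lemma \ref{degree_lem} \eqref{degree2} and Theorem \ref{known_thm} \eqref{known4}. So we may apply the lemmas to the whole of $\sC_x$.

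The set $Z\subset\pr^2$ contains four points in linearly general position. This is clear if $r=2$. If $r=1$, take two points on each of two components with different spans. Since $1.01\cdot\frac{29}8e^{-2}<1/2$, we get $\deg\sC_x=4$. Hence $\sC_x$ is a smooth complete intersection of two quadrics, or it has exactly two components.

Suppose that there are two components. Let $\sU'\subset\sU$ be the family of free curves. The smooth morphism $\sU'\to X$ factors through a normal irreducible double cover of $X$. As $X$ is simply connected, this cover has a nonzero branch divisor. That divisor is ample, so it meets the curves. Its pullback to $\sU'$ is then nonempty and nonreduced, which contradicts smoothness.

\emph{The case $q=1$.} Apply the lemmas to the whole of $\sC_x$. Since $1.01\cdot\frac43e^{-1}<1/2$, we get $\deg\sC_x\leq 3$. So $\sC_x$ is irreducible, and it is smooth by Lemma \ref{degree_lem} \eqref{degree1}.
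\end{proof}

\section{The index}\label{index_section}

This section uses no hypothesis on the volume. The passage from triviality on rational curves to flatness is modeled on the Ward correspondence and on arguments of Hwang and Mok (see \cite{H1}; compare \cite{AW}). Manifolds for which $\sC_x$ is a complete intersection are also studied in \cite{CL}.

\begin{proposition}\label{index_prop}
Assume that $X$ has Picard number one, $n\geq 10$, and $\sC_x\subset\pr(T_xX)$ is a smooth complete intersection of two quadrics for general $x$. Then $X$ has index $n-1$.
\end{proposition}

\begin{proof}
Here $q=2$ and $d=n-1$. It is enough to find a line bundle of degree one on the curves of $\sK$.

Let $\sK^0\subset\sK$ be the Zariski open set of standard curves for which the forms $Q_1,Q_2$ of Section \ref{second_section} are coprime. Let $\sU^0$ be its universal family. Every curve through a general point $x$ belongs to $\sK^0$. Indeed, it is standard by Theorem \ref{known_thm} \eqref{known1}. Each quadric containing $\sC_x$ has corank at most one, so every nontrivial combination of $Q_1,Q_2$ has rank at least $n-5\geq 3$.

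The open set $X^0:=\ev(\sU^0)$ contains complete curves, so its complement has codimension at least two. Hence $X^0$ is simply connected, and $H^2(X^0,\Z)=H^2(X,\Z)=\operatorname{Pic}X$.

\emph{Step 1: a bundle of jets.} Let $\Lambda$ be a local $d$-th root of $-K_X$. Any two such roots are locally isomorphic, uniquely up to a constant. So the twisted jet bundles $\sP^i:=J^i\Lambda\otimes\Lambda^{-1}$ are defined on all of $X$.

On a standard curve $C=\pr^1$ the root is $\sO(1)$. The $2$-jets of global sections of $\sO(1)$ form a complement to $K_C^2\otimes\sO(1)$ in $J^2\sO(1)$. Restricting jets to the curves and projecting along this complement gives a homomorphism
\[
\Phi\colon\ev^*\sP^2\to K_{\sU^0/\sK^0}^{2}.
\]
On $S^2\Omega_X\subset\sP^2$ it is evaluation on the tangent direction. For $u\in\sU^0$ over $x\in X^0$, let $\sV_u\subset\sP^2_x$ be the subspace killed by $\Phi$ at all points of $\sU^0_x$ near $u$. Then $\sE_u:=\sV_u\cap S^2\Omega_{X,x}$ is the space of quadrics containing the germ \eqref{germ_eq}.

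Such a quadric has no terms $t^2$ or $ty_i$, and it is determined by its coefficients of $tz_1$ and $tz_2$. To see this, suppose that $G(y)+L_1(y)z_1+L_2(y)z_2+G'(z)$ vanishes on the germ. The terms of order two in $\eta$ give $G=0$. Those of order three give $L_1Q_1+L_2Q_2=0$, so $L_1=L_2=0$ by coprimality. Those of order four give $G'(Q_1,Q_2)=0$, so $G'=0$. Thus $\dim\sE_u\leq 2$ and $\dim\sV_u\leq n+3$ for every $u$.

For general $x$, the space $\sV_u$ is the kernel of $\sP^2_x\to H^0(\sC_x,\sO(2))$. It has dimension $n+3$, by projective normality. Now $\sV_u$ is the common kernel of the jets of $\Phi$ along the fibers of $\ev$, so its dimension is upper semicontinuous. Hence the $\sV_u$ form a subbundle of rank $n+3$ on $\sU^0$. This subbundle is constant on the general fibers of the submersion $\ev$, so it descends to $X^0$. We obtain an exact sequence of vector bundles
\[
0\to\sE\to\sV\to\sP^1\to 0
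\]
on $X^0$, where $\sE$ has rank two.

\emph{Step 2: we have $\sV|_C\simeq\sO(-1)^{n+3}$ for every $C$ in $\sK^0$.} The coefficients of $tz_1$ and $tz_2$ identify $\sE|_C$ with the dual of $T_C\otimes\sO^2$, where $\sO^2$ is the trivial quotient of $T_X|_C$. So $\sE|_C\simeq\sO(-2)^2$. The bundle $J^1\Lambda|_C$ is an extension of $J^1\sO(1)\simeq\sO^2$ by $N_C^*(1)\simeq\sO^p\oplus\sO(1)^2$. Thus $J:=\sV|_C\otimes\sO(1)$ fits into
\[
0\to\sO(-1)^2\to J\to J^1\Lambda|_C\simeq\sO^{p+2}\oplus\sO(1)^2\to 0,
\]
and it has degree zero.

The Spencer operator restricts to a map $\partial\colon J\to J^1\Lambda|_C\otimes K_C$ satisfying $\partial(h\phi)=h\,\partial\phi+\bar\phi\otimes dh$ for functions $h$. Here $\bar\phi$ is the $1$-jet underlying $\phi$. If $J$ were not trivial, it would have a summand of positive degree. By the sequence above, that summand would be $\sO(1)$ and would map isomorphically onto a direct summand of $J^1\Lambda|_C$. Composing $\partial$ with a retraction would give a holomorphic connection on $\sO(1)$, which is impossible.

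\emph{Step 3: flatness.} The bundle of algebras $\sA:=\End\sV$ is trivial on every curve of $\sK^0$. So $\ev^*\sA$ has a canonical connection along the curves, compatible with the product. The germ \eqref{germ_eq} spans the tangent space. Hence, near any point of $X^0$, there are $n$ local sections of $\ev$ with independent tangent directions. Differentiation along these directions defines a local connection on $\sA$.

This connection does not depend on the choices. Indeed, at a general point $x$, its difference from the canonical one is an element of
\[
\End\sA_x\otimes H^0(\sC_x,\sO(1))=\End\sA_x\otimes\Omega_{X,x}
\]
which vanishes in $n$ independent directions. So we get a holomorphic connection on $\sA$ over $X^0$, compatible with the product.

Contracting its curvature with the tangent direction of a curve gives a map from the ample bundle $T_C\otimes T_X|_C$ to the trivial bundle $\End\sA|_C$. Such a map is zero. Since the tangent directions span, the connection is flat.

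As $X^0$ is simply connected, $\sA$ is a trivial bundle of matrix algebras. An idempotent of rank one splits off a line bundle from $\sV$. By Step 2, its dual has degree one on the curves. Its first Chern class gives the required element of $\operatorname{Pic}X$.
\end{proof}

\section{Proofs}\label{proof_section}

\begin{proof}[Proof of Theorem \ref{theta_thm}]
If $q=0$, then $X\simeq\pr^n$ by Theorem \ref{known_thm} \eqref{known3}. Otherwise, by Propositions \ref{linear_prop} and \ref{nonlinear_prop}, the variety $\sC_x$ is a smooth hypersurface or a smooth complete intersection of two quadrics. In the first case $X\simeq Q^n$, by Theorem \ref{known_thm} \eqref{known6}.

In the second case, Proposition \ref{index_prop} gives $-K_X=(n-1)H$ with $H\in\operatorname{Pic}X$. So $X$ is a del Pezzo manifold, and $H^n\leq 4$ by \cite{TF}. On the other hand,
\[
\frac12\leq\Theta\leq\Bigl(\frac{n-1}{n+1}\Bigr)^nH^n<e^{-2}H^n.
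\]
Hence $H^n=4$, and $X$ is an intersection of two quadrics by \cite{TF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We have $\beta(X)=1$, so Theorem \ref{theta_thm} applies. Conversely, the three families have volumes $(n+1)^n$, $2n^n$ and $4(n-1)^n$, all of which exceed $\frac12(n+1)^n$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ricci_cor}]
The manifold $X$ is Fano of Picard number one. Write $(n+1)[\omega]=2\pi t\,c_1(X)$. The metric $\omega':=(n+1)\omega/t$ lies in $2\pi c_1(X)$ and satisfies $\Ric\omega'\geq t\omega'$. The greatest Ricci lower bound in this class equals $\beta(X)$ by \cite{BBJ, CRZ}, so $t\leq\beta(X)$. Therefore
\[
\frac{\vol(X,\omega)}{\vol(\pr^n,\omega_{FS})}=\frac{t^n(-K_X)^n}{(n+1)^n}\leq\Theta(X),
\]
and Theorem \ref{theta_thm} applies.
\end{proof}

\end{document}
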